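# The closed convex real projective orbifolds: The characteristic hypersurfaces and the outer automorphism groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega/\Gamma$ be a closed properly convex real projective orbifold of dimension $n\ge 3$, where $\Omega$ is not a join. A *wall* is a hyperplane section of $\Omega$ that is a join. We prove that the walls cover finitely many closed totally geodesic hypersurfaces. This extends the canonical tori found by Benoist in dimension three and by Bobb in higher dimensions.

We then show that a straight $(n-1)$-simplex has uniformly bounded area away from these hypersurfaces.

Lastly, we determine the outer automorphism group up to finite index. It is virtually free abelian. For a manifold, it is virtually generated by the Dehn twists along the hypersurfaces, so it is finite when there is no wall. We assume neither strict convexity nor relative hyperbolicity.

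# Chapter 1. Introduction

## 1.1. History and motivations

Mostow rigidity fails for convex real projective structures. By the openness theorem of Koszul and the closedness theorem of Benoist [3], the holonomies of such structures on a closed indecomposable manifold $M$ fill out components of the character space, and these components may have positive dimension. Choi [10] studies the same openness and closedness for orbifolds with radial or totally geodesic ends. He allows end groups with infinite virtual center, and he excludes essential annuli and tori by hypothesis.

Two questions underlie this theory. First, can a closed convex projective manifold be cut canonically along the totally geodesic hypersurfaces that would produce such ends? Second, how large is the group $\mathrm{Out}(\pi_1(M))$, which acts on the character space by changing the marking?

In dimension three, Benoist [4] proved that the properly embedded triangles cover the tori and Klein bottles of the geometric decomposition. Johannson's theory [14] then describes the outer automorphism group. In higher dimensions, Bobb [9] proved that the properly embedded simplices of codimension one cover finitely many disjoint virtual tori. See [18] for geometric decompositions in dimension four, and [15] for the Riemannian analogue.

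However, simplices are not the only joins of codimension one. Blayac and Viaggi [8] constructed examples, in every dimension at least three, containing cones over ellipsoids.

The second question is understood in negative curvature. For a closed aspherical manifold of dimension at least three with a hyperbolic fundamental group, the outer automorphism group is finite [12]. This covers the strictly convex case by [1]. The usual method, that of Paulin [17], produces an action on a real tree. It needs hyperbolicity or relative hyperbolicity, which we do not have here.

We answer both questions for all closed indecomposable convex projective manifolds of dimension at least three.

## 1.2. Some definitions

Let $V=\mathbb R^{n+1}$. A *cone* is a convex cone that is open in its span and whose closure contains no line. Its dimension is that of its span.

- A cone is *decomposable* if it is a direct sum $A\oplus B$ of two nonzero cones. Its projectivization is then a join.
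- Every cone is uniquely a direct sum of indecomposable cones, its *factors*.
- A *proper summand* is a sum of some, but not all, of the factors.

Let $C$ be an open cone in $V$, and let $\Omega\subset\mathbb RP^n$ be its image. Let $\Gamma\subset \mathrm{SL}_\pm(V)$ be a discrete group preserving $C$, with $\mathcal O=\Omega/\Gamma$ compact. Then $C$ is called *divisible*. We call $\mathcal O$ *indecomposable* if $C$ is.

**Definition 1.1.** A *wall* is a nonempty decomposable cone of the form $S=C\cap W$, where $W$ is a hyperplane of $V$.

We use the same word for its image in $\Omega$. We write $\Gamma_X$ for the stabilizer of a set $X$. Suppose that $\Gamma$ is torsion-free.

- $Z_S$ is the group of elements of $\Gamma_S$ that preserve both sides of $S$ and act by a scalar on each factor of $S$. It is free abelian of finite rank.
- The *twist group* $\mathcal T_S$ consists of the $z\in Z_S$ with $\gamma z\gamma^{-1}=z^{\pm1}$ for all $\gamma\in\Gamma_S$. The sign is $+$ exactly when $\gamma$ preserves the sides of $S$.

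## 1.3. The decomposition and rigidity theorems

**Theorem 1.2.** *Let $\mathcal O=\Omega/\Gamma$ be a closed indecomposable properly convex real projective $n$-orbifold, $n\ge3$. Then the following hold.*

- *The family of walls is locally finite in $\Omega$.*
- *The walls cover finitely many closed immersed totally geodesic hypersurfaces $\Sigma_1,\dots,\Sigma_m$, $m\ge0$.*
- *A closed immersed totally geodesic hypersurface covers some $\Sigma_i$ if and only if its fundamental group has an infinite virtual center.*

We call the $\Sigma_i$ the *characteristic hypersurfaces*, and we choose a wall $S_i$ over each of them. We do not claim that they are disjoint. Proposition 3.8 describes how they can cross.

**Theorem 1.3.** *Assume as in Theorem 1.2, and fix a $\Gamma$-invariant Riemannian metric on $\Omega$. For every $\delta>0$ there is a constant $K$ with the following property. Every straight $(n-1)$-simplex in $\Omega$ has area at most $K$ outside the $\delta$-neighborhood of the union of the walls.*

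Our main result is the following.

**Theorem 1.4.** *Let $M$ be a closed indecomposable properly convex real projective $n$-manifold, $n\ge3$. The Dehn twists along the characteristic hypersurfaces define an injective homomorphism*
$$\mathcal T_{S_1}\oplus\cdots\oplus\mathcal T_{S_m}\longrightarrow \mathrm{Out}(\pi_1(M))$$
*whose image has finite index. If $\Sigma_i$ is two-sided, then $\mathcal T_{S_i}$ is the center of $\pi_1(\Sigma_i)$.*

**Corollary 1.5.** *Assume as in Theorem 1.2. Then $\mathrm{Out}(\Gamma)$ is virtually free abelian of finite rank. Moreover, exactly one of the following holds.*

- *There is no wall, and every finite-index subgroup of $\Gamma$ has a finite outer automorphism group.*
- *A finite manifold cover $M'$ of $\mathcal O$ contains an embedded two-sided closed totally geodesic hypersurface whose fundamental group has an infinite center, and $\mathrm{Out}(\pi_1(M'))$ is infinite.*

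In particular, if $\mathrm{Out}(\Gamma)$ is infinite, then $\Gamma$ virtually splits over a subgroup with an infinite center.

**Corollary 1.6.** *Let $M$ be as in Theorem 1.4, and let $\Sigma\subset M$ be the union of the characteristic hypersurfaces. Every class in $H_{n-1}(M;\mathbb R)$ of Gromov norm zero comes from $H_{n-1}(\Sigma;\mathbb R)$.*

The closest predecessor of Theorem 1.3 is the theorem of Tamburelli [20] that straight $n$-simplices have bounded volume. As he does, we work in logarithmic coordinates and bound the size of the region of a given thickness. In codimension one, a simplex can have arbitrarily large area, and the problem is to show that the excess lies along walls.

Deducing finiteness from the areas of straight simplices is an idea of Thurston and Gromov. Our treatment of twists is modelled on that for graphs of groups [16]. For centralizers in convex projective geometry, compare [13]. We do not treat joins of higher codimension or noncompact orbifolds.

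## 1.4. Outline

In Part 1, we construct a positive projection onto each wall and prove Theorem 1.2. In Part 2, we prove Theorem 1.3 and Corollary 1.6. In Part 3, we show that automorphisms have only finitely many restrictions, up to conjugacy, to the pieces cut out by the walls. We then compute centralizers and prove Theorem 1.4 and Corollary 1.5.

# Part 1. The characteristic hypersurfaces

# Chapter 2. Preliminary

## 2.1. The order and the norms

We write $y\le y'$ if $y'-y\in \mathrm{Cl}(C)$. A linear map is *positive* if it preserves this order. Let $C^\vee\subset V^*$ be the set of functionals that are nonnegative on $C$. For $x\in C$, put
$$\|y\|_x=\min\{r\ge0: -rx\le y\le rx\},\qquad C^\vee_x=\{f\in C^\vee: f(x)\le1\}.$$
We denote the dual norm by $\|f\|_x$ also. We use the following elementary facts.

- $\|f\|_x$ is nondecreasing and homogeneous of degree one in $x$. It equals $f(x)$ when $f\in C^\vee$.
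- The dual unit ball is the convex hull of $C_x^\vee\cup -C^\vee_x$. Hence every $f$ equals $f_1-f_2$ with $f_i\in C^\vee$ and $f_1(x)+f_2(x)\le\|f\|_x$.
- $\max\{f(y):f\in C^\vee_x\}=\min\{r\ge0:y\le rx\}$.
- If a subspace $W$ meets $C$, every functional on $W$ that is nonnegative on $C\cap W$ extends to an element of $C^\vee$. This is the Hahn–Banach theorem.

Distances between points of a cone refer to the Hilbert metric of its projectivization. If two sequences stay at a bounded distance and converge projectively, then their limits lie in the same open face.

**Lemma 2.1.** *Let $g$ be a linear automorphism of a cone $T$.*

(i) *If $g$ has bounded displacement on $T$, then $g$ is a scalar on each factor.*

(ii) *If $g$ is a scalar on a hyperplane meeting $T$, then $g^2$ is a scalar.*

*Proof.* (i) The map $g$ fixes every extreme ray. So it preserves each factor, and its eigenspaces decompose that factor.

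(ii) After rescaling, $g$ fixes a point of $T$ and so preserves a norm. An isometry that fixes a hyperplane pointwise has order at most two. ∎

The group $\mathbb R_+\Gamma$ acts cocompactly on $C$. Given a sequence in $C$, we may therefore apply elements of this group and pass to a subsequence so that it converges in $C$. We call this *normalizing* the sequence. All accompanying data are moved by the same elements.

## 2.2. Divisible cones

**Theorem 2.2.** *Let a discrete group $\Lambda$ of automorphisms of a cone $T$ act properly and cocompactly on its projectivization. Let $D_1,\dots,D_r$ be the factors of $T$.*

(i) (Benzécri [5]) *The linear images of $T$ form a closed set in the space of open cones in $\mathrm{span}\,T$.*

(ii) (Vey [21], Benoist [2]) *Each $D_j$ is divisible, and so is the dual of $T$. Every finite-index subgroup of $\Lambda$ preserving $D_j$ is irreducible on $\mathrm{span}\,D_j$. The elements of $\Lambda$ that are scalars on all factors map onto a lattice in $\mathbb R_+^r/\mathbb R_+$.*

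(iii) (Blayac [7]) *If $T$ is indecomposable and not symmetric, then the attracting points of the proximal elements of $\Lambda$ are dense in the projective boundary. In particular, the extreme points are dense there.*

From now on, $C$ is divisible and indecomposable. The next lemma is due to Benzécri.

**Lemma 2.3.** *Let $U$ be a nonzero proper subspace of $V$ spanned by $U\cap \mathrm{Cl}(C)$. Then $U^\perp$ is not spanned by $U^\perp\cap C^\vee$.*

*Proof.* Otherwise the image $C'$ of $C$ in $V/U$ is a cone. Identify $V/U$ with a complement of $U$. Let $g_s$ be the identity on $U$ and the multiplication by $s$ on the complement. As $s\to\infty$, the cones $g_sC$ converge to $A\oplus C'$, where $A$ is the relative interior of $U\cap \mathrm{Cl}(C)$. By Theorem 2.2(i), $C$ is decomposable, a contradiction. ∎

# Chapter 3. The local finiteness of walls

For a wall $S=C\cap W$, we choose $\lambda\in V^*$ with kernel $W$, and we put $h(x)=\|\lambda\|_x$. The letter $K$ denotes positive constants that do not depend on the wall and may change from line to line.

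## 3.1. The projection to a wall

In this section we allow any $n\ge2$.

**Lemma 3.1.** *Let $S_k=A_k\oplus B_k$ be walls containing points $x_k\to x\in C$. Along a subsequence, the spans of $A_k$ and $B_k$ converge to those of $A$ and $B$, for a wall $A\oplus B$ containing $x$.*

*Proof.* Let $\pi_k$ be the projection of $\mathrm{span}\,S_k$ onto $\mathrm{span}\,A_k$ along $\mathrm{span}\,B_k$. Both $\pi_k$ and $1-\pi_k$ are positive, so they have norm at most one at $x_k$. A limit $\pi$ is a projection of the same rank on the limit hyperplane, and $\pi$ and $1-\pi$ are positive. ∎

**Lemma 3.2.** *There are $K,\alpha>0$ such that, for every wall $A\oplus B$,*
$$h(a+sb)\le Ks^\alpha h(a+b)\qquad(a\in A,\ b\in B,\ 0<s\le1).$$

*Proof.* By iteration, it suffices to find $s_0\in(0,1)$ such that $h(a+s_0b)\le h(a+b)/2$ always holds. Suppose that there are counterexamples with $s_k\to0$. Normalize the points $a_k+s_kb_k$, and scale $\lambda_k$ to have norm one there. By Lemma 3.1, we obtain a wall $A\oplus B$ and points $a\in A$, $b\in B$ with $h(a+tb)\le2$ for all $t\ge1$.

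Write $\lambda=f_t-f'_t$ with $f_t,f'_t\in C^\vee$ and $(f_t+f'_t)(a+tb)\le2$. Letting $t\to\infty$, we get $\lambda=f-f'$, where $f,f'\in C^\vee$ vanish at $b$. They therefore vanish on $U=\mathrm{span}\,B$.

Also, every functional on $W$ that is nonnegative on $A$ and zero on $B$ extends to an element of $C^\vee$. These extensions and $f,f'$ span $U^\perp$. This contradicts Lemma 2.3. ∎

**Lemma 3.3.** *Let $S=A\oplus B$ be a wall.*

(i) *The projection $W\to \mathrm{span}\,A$ along $\mathrm{span}\,B$ has a unique positive extension $P_A:V\to \mathrm{span}\,A$.*

(ii) *The projection $P=P_A+P_B:V\to W$ satisfies $y\le K\,Py$ for all $y\ge0$.*

*Proof.* (i) Let $g\in W^*$ be nonnegative on $A$ and zero on $B$. Two extensions $f,f'\in C^\vee$ of $g$ differ by some $c\lambda$, and
$$|c|\,h(a+tb)\le (f+f')(a+tb)=2g(a).$$
By Lemma 3.2, $h(a+tb)\to\infty$ as $t\to\infty$. Hence $c=0$. The extension is thus unique, so it is additive and homogeneous in $g$. This gives a linear map $(\mathrm{span}\,A)^*\to V^*$, whose transpose is $P_A$.

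(ii) Otherwise there are walls $S_k$ and points $y_k\in C$ with $\|y_k\|_{x_k}\to\infty$, where $x_k=P_ky_k\in S_k$. Normalize the $x_k$. Each $P_k$ is positive and fixes $x_k$, so it has norm one at $x_k$. In the limit we obtain a positive projection $P$ onto a hyperplane meeting $C$.

The vectors $y_k/\|y_k\|_{x_k}$ subconverge to a nonzero $u\ge0$ with $Pu=0$. The functionals $f\circ P$, for $f\in C^\vee$, lie in $C^\vee$ and span $u^\perp$. This contradicts Lemma 2.3. ∎

By uniqueness, $P_A$ is the sum of the maps $P_D$ over the factors $D$ of $A$. So $P$ depends only on $S$.

**Lemma 3.4.** *Let $S$ be a wall.*

(i) *If $S=A\oplus B$, then $\mathrm{Cl}(A)=\mathrm{Cl}(C)\cap\ker P_B$. In particular, $\mathrm{Cl}(A)$ is a face of $\mathrm{Cl}(C)$.*

(ii) *Let $x\in C$ be a sum of at most three vectors $y_j\ge0$, and let $0<s\le1$. Suppose that for each $j$ there is a proper summand $B_j$ of $S$ with $P_{B_j}y_j\le sP_{B_j}x$. Then*
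$$\|w-Pw\|_{Px}\le Ks^\alpha$$
*holds for $w=x$, and for every $w$ with $0\le w\le y_j$ for some $j$.*

*Proof.* (i) Suppose $y\ge0$ and $P_By=0$. By Lemma 3.3, there are $a\in A$ and $b\in B$ with $y\le a+sb$ for all $s>0$. Lemma 3.2 gives $\lambda(y)=0$. Thus $y=Py\in \mathrm{Cl}(A)$.

(ii) Write $S=A_j\oplus B_j$ and $z=Px$. If $0\le w\le y_j$, then
$$w\le KPw\le K(P_{A_j}z+sP_{B_j}z).$$
So $|\lambda(w)|\le Ks^\alpha h(z)$ by Lemma 3.2. The operator $1-P$ has rank one, kernel $\ker\lambda$, and norm at most two at $z$. Hence $\|w-Pw\|_z\le2|\lambda(w)|/h(z)$. The case $w=x$ follows by summing. ∎

**Lemma 3.5.** *Let an automorphism $z$ of $C$ act on the factors of a wall $S$ by scalars that are not all equal. Then the largest of these scalars is the spectral radius of $z$, and its eigenspace in $V$ is the span of a proper summand of $S$.*

*Proof.* Let $\mu>\mu'$ be the two largest values of the scalars. Write $S=A\oplus B$, where $A$ corresponds to $\mu$, and let $\lambda\circ z=\nu\lambda$. For $x=a+b\in S$,
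$$|\nu|^kh(x)=h(z^kx)\le\mu^kh\big(a+(\mu'/\mu)^kb\big)\le K\mu^k(\mu'/\mu)^{\alpha k}h(x).$$
Hence $|\nu|<\mu$. ∎

## 3.2. A wall is determined by a summand

From now on, $n\ge3$.

**Proposition 3.6.** *Two distinct walls have no common proper summand.*

*Proof.* Suppose first that $C$ is symmetric, of rank $r$ and Peirce constant $d$; see [11]. A face of rank $p$ has dimension $p+dp(p-1)/2$. Two faces meeting only in $0$ have ranks $p,q$ with $p+q\le r$. Their sum can have codimension one only if $p+q=r$ and $dpq=1$, and then $n=2$. By Lemma 3.4(i), there is no wall.

Now let $C$ be nonsymmetric, and let $S=A\oplus B$ and $S'=A'\oplus B$ be distinct walls.

(I) Suppose $\dim A\ge2$. By the proof of Lemma 3.3(i), $\ker P_A$ is the common kernel of the elements of $C^\vee$ that vanish on $B$. So $\ker P_A=\ker P_{A'}$, and hence $P_AP_{A'}=P_A$.

The functional $\lambda\circ P_{A'}$ is nonzero on $\mathrm{span}\,A$, since $A'\not\subset W$. The relative boundary $\partial A$ spans $\mathrm{span}\,A$. Thus $O=\{a\in\partial A:\lambda(P_{A'}a)\ne0\}$ is nonempty and open in $\partial A$. Consider the map
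$$O\times(0,1)\times B\to \mathrm{Cl}(C),\qquad (a,s,b)\mapsto(1-s)a+sP_{A'}a+b.$$
Applying $P_A$ to the image point gives $a$, and applying $\lambda$ gives $s\lambda(P_{A'}a)$. So the map is injective. Its image lies in $\partial C$, because $P_A(C)\subset A$.

The domain is a manifold of dimension $\dim A+\dim B=n$. By invariance of domain, the image is open in $\partial C$. No point of the image lies on an extreme ray. This contradicts Theorem 2.2(iii).

(II) Suppose $\dim A=1$. Let $A^*$ and $B^*$ be the relative interiors of $C^\vee\cap B^\perp$ and $C^\vee\cap A^\perp$ respectively. The hyperplane $(\ker P)^\perp$ meets $C^\vee$ in $\mathrm{Cl}(A^*)\oplus \mathrm{Cl}(B^*)$. It meets the interior of $C^\vee$ by Lemma 3.3(ii). So $A^*\oplus B^*$ is a wall of the dual cone.

In the same way, $S'$ gives a wall $A^*\oplus B'^*$ with the same $A^*$. Since $\dim B^*=n-1\ge2$, case (I) for the dual cone gives $B^*=B'^*$. Lemma 3.4(i) shows that $\mathrm{Cl}(A)=\mathrm{Cl}(C)\cap(B^*)^\perp$. Hence $A=A'$, a contradiction. ∎

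**Proposition 3.7.** *The family of walls is locally finite.*

*Proof.* Suppose not. By Lemma 3.1, there are walls $S_k=A_k\oplus B_k$ converging to a wall $S=A\oplus B$, with $S_k\ne S$. There are also points $a_k\in A_k$ and $b_k\in B_k$ converging to $a\in A$ and $b\in B$.

If $P_Ba_k=0$ and $P_Ab_k=0$, then $S_k=S$ by Lemma 3.4(i). So we may assume $P_Ba_k\ne0$ for all $k$.

Fix a small $\epsilon>0$. For $t_k>0$, put
$$a'_k=t_ka_k,\qquad y_k=a'_k+b_k\in S_k,\qquad z_k=P_Aa'_k+P_Bb_k\in S.$$
The norm $\|\cdot\|_{z_k}$ on $\mathrm{span}\,B$ does not depend on $t_k$. Since $P_Ba_k\to0$, we can choose $t_k\to\infty$ with $\|P_Ba'_k\|_{z_k}=\epsilon$. Then
$$P_Ba'_k\le\epsilon P_Bb_k,\qquad P_Ab_k\le\epsilon_kP_Aa'_k\quad\text{with }\epsilon_k\to0.$$
For $\epsilon$ small enough, Lemma 3.4(ii) gives $z_k/2\le y_k\le3z_k$.

Normalize the $z_k$. The translates of $S$ and $S_k$ converge to walls $A_\infty\oplus B_\infty$ and $A'\oplus B'$. The translates of $a'_k$ and $b_k$ converge to $a'\in A'$ and $b'\in B'$. By the uniqueness in Lemma 3.3, the positive projections converge to those of the limit wall. Hence
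$$P_{A_\infty}b'=0,\qquad P_{B_\infty}a'\ne0.$$
By Lemma 3.4(i), the first equation gives $B'\subset \mathrm{Cl}(B_\infty)$. Since these are open faces of the same dimension, $B'=B_\infty$. The second relation gives $A'\ne A_\infty$. So the two limit walls are distinct and share a proper summand. This contradicts Proposition 3.6. ∎

## 3.3. The proof of Theorem 1.2

The first item is Proposition 3.7. A locally finite invariant family of closed sets, for a cocompact action, has finitely many orbits. Moreover, the stabilizer of each member acts cocompactly on it. This gives the second item. The same principle applies to the nonempty intersections of walls.

By Theorem 2.2(ii), $\Gamma_S$ has an infinite virtual center. Conversely, let a subgroup of $\Gamma$ act cocompactly on a hyperplane section and have a central element $z$ of infinite order. Then $z$ has bounded displacement on the section. By Lemma 2.1, $z$ is a scalar on each factor but not on the whole section. So the section is a wall. ∎

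## 3.4. The crossings of walls

**Proposition 3.8.** *Let $T$ be a nonempty intersection of walls. Let $S'=C\cap\ker\lambda'$ be a wall that meets $T$ but does not contain it.*

(i) *Either $\lambda'$ is nonzero on exactly one factor of $T$, or it is nonzero on exactly two factors and both are rays.*

(ii) *If $T$ is a wall, then the first alternative holds.*

(iii) *No three walls share a section of $C$ of codimension two.*

*Proof.* (i) Let $\Lambda\subset\Gamma_T$ be the subgroup preserving each factor. Let $H$ be the group of positive scalings of the factors. By Theorem 2.2(ii), the elements of $\mathbb R_+\Lambda$ that act as elements of $H$ give a cocompact subgroup $Z\subset H$.

Suppose that $T=A\oplus B$ and that $\lambda'$ is nonzero on both summands. We claim that $\lambda'$ has no zero in $A$. Let $g_k$ multiply $A$ by $k$ and fix $B$. Choose $z_k\in Z$ with $g_k^{-1}z_k$ bounded. The functionals $k^{-1}\lambda'\circ z_k$ are nonzero on $B$, and they subconverge to a nonzero functional vanishing on $B$. If $\lambda'$ had a zero in $A$, the kernel of the limit would meet $T$. This would contradict local finiteness, and the claim follows.

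Now suppose that $\lambda'$ is nonzero on at least two factors. By the claim, it has a constant sign on each of them. Both signs occur, since $S'$ meets $T$. Say $\lambda'>0$ on $D_1$ and $\lambda'<0$ on $D_2$. The claim for $A=D_1\oplus D_2$ shows that $\lambda'$ vanishes on all other factors.

For every $\gamma\in\Lambda$, the kernel of $\lambda'\circ\gamma$ meets every $H$-orbit in $T$. So some $Z$-translate of this kernel meets a fixed compact set. By local finiteness, the line spanned by $\lambda'|_{\mathrm{span}\,D_1}$ has a finite $\Lambda$-orbit. The irreducibility in Theorem 2.2(ii) gives $\dim D_1=1$. Likewise $\dim D_2=1$.

(ii) Let $T=S=C\cap\ker\lambda$. Suppose that the second alternative holds, with rays spanned by $e_1,e_2$ and $\lambda'(e_1)=1=-\lambda'(e_2)$. Then $e_1+e_2$ spans an extreme ray of $\mathrm{Cl}(S\cap S')$.

Apply (i) with the two walls exchanged. Since $\dim S'\ge3$, we can write $S'=A'\oplus B'$ with $\lambda|_{B'}=0$. The extreme ray then lies in $\mathrm{Cl}(A')$ or in $\mathrm{Cl}(B')$. Both are faces of $\mathrm{Cl}(C)$. So one of them contains $e_1$, and $\lambda'(e_1)=0$, a contradiction.

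(iii) Suppose that three walls contain $T'=S\cap S'$. Let $D$ be the factor of $S$ on which $\lambda'$ is nonzero. Choose $z\in\Gamma_S$ that is a scalar on each factor, with its scalar $\mu$ on $D$ larger than the others.

Then $z$ preserves $T'$, and a power $z^k$ preserves the three walls. It fixes three lines in the plane $V/\mathrm{span}\,T'$, so it acts there by the scalar $\mu^k$. Hence it acts on $V/\mathrm{span}\,S$ by $\mu^k$. This contradicts the inequality $|\nu|<\mu$ in the proof of Lemma 3.5. ∎

# Part 2. The areas of straight simplices

# Chapter 4. The area estimate

## 4.1. The logarithmic coordinates

Let $v_1,\dots,v_n\in C$ be independent, with span $U$. All constants in this chapter are independent of the $v_i$. For $t\in\mathbb R^n$ and $I\subset\{1,\dots,n\}$, put
$$w_i=e^{t_i}v_i,\qquad w_I=\sum_{i\in I}w_i,\qquad x=x(t)=\sum_{i=1}^nw_i .$$
The map $t\mapsto[x(t)]$ parametrizes the open simplex by $\mathbb R^n/\mathbb R(1,\dots,1)$. We write $e_I$ for the indicator vector of $I$.

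Let $(\xi_i)$ be the basis of $U^*$ dual to $(w_i)$. Let $\kappa_i(t)\ge1$ be the norm of $\xi_i$ on $(U,\|\cdot\|_x)$, and put $\kappa=\max_i\kappa_i$. Thus $\kappa$ is large where the simplex is thin.

For $\beta\ge0$, we have
$$t_j-t_i\le t'_j-t'_i+\beta\ \text{ for all } j\quad\Longrightarrow\quad\kappa_i(t)\le e^\beta\kappa_i(t'). \tag{4.1}$$
Indeed, we may assume $t_i=t'_i$. Then $\xi_i$ is the same at both points, and $x(t)\le e^\beta x(t')$.

Next,
$$\text{the Jacobian of } t\mapsto[x(t)] \text{ is at most } K/\kappa(t). \tag{4.2}$$
To see this, note that by cocompactness the Jacobian is comparable to the norm at $x$ of $w_1\wedge\dots\wedge w_n$. Choose $i$ and a unit vector $y\in U$ with $\xi_i(y)=\kappa$. Replacing $w_i$ by $y$ multiplies the wedge product by $\kappa$. The result is a product of vectors of norm at most one.

Let $m_I(t)$ be the Lebesgue measure of the convex set
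$$\{(f(w_i))_{i\in I}:f\in C^\vee_x\}\subset[0,1]^I .$$
Each $\pm\xi_i/\kappa$ extends to an element of the dual unit ball, which lies in $C^\vee_x-C^\vee_x$. So the difference body of this convex set contains the $\ell^1$-ball of radius $1/\kappa$. A convex body and its difference body have comparable volumes. Therefore
$$K^{-1}\kappa^{-n}\le m_I\le1. \tag{4.3}$$

We call a wall *$\epsilon$-close at $t$* if its projection $P$ satisfies $\|y-Py\|_x\le\epsilon\|y\|_x$ for all $y\in U$.

There is $\epsilon_0\in(0,1/5)$ such that at most one wall is $\epsilon_0$-close at any $t$. Otherwise, normalize a sequence of counterexamples with $\epsilon\to0$. By Proposition 3.7, the two walls are constant along a subsequence. Both of them span the limit of the hyperplanes $U$, which is absurd.

## 4.2. The estimate along a line

**Lemma 4.1.** *Let $I$ be a nonempty proper subset of $\{1,\dots,n\}$, and put $t(s)=t+se_I$. Let $J$ be a compact interval, and let $L\ge1$. Suppose $\kappa(t(s))\le e^L$ at both endpoints of $J$.*

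*Then there is a set $X\subset\mathbb R$ of at most $KL$ points with the following property. If $\ell\ge1$ and $[s-\ell,s+\ell]\subset J\setminus X$, then some wall $A\oplus B$ is $\epsilon_0$-close at $t(s)$ and satisfies there*
$$P_Bw_I\le e^{-\ell}P_Bw_{I^c},\qquad P_Aw_{I^c}\le e^{-\ell}P_Aw_I. \tag{4.4}$$

*Proof.* Let $U_1$ and $U_2$ be the spans of the $v_i$ for $i\in I$ and $i\notin I$ respectively. Let $a=w_I$ and $b=w_{I^c}$ at $t(s)$. Up to factors independent of $\sigma$:

- $m_I(t(s+\sigma))$ is the volume of the restriction of $C^\vee_{a+e^{-\sigma}b}$ to $U_1$;
- $m_{I^c}(t(s+\sigma))$ is the volume of the restriction of $C^\vee_{e^{\sigma}a+b}$ to $U_2$.

So $m_I$ is nondecreasing and $m_{I^c}$ is nonincreasing along the line. Put $\Phi=\log m_I-\log m_{I^c}$ and $\epsilon=\epsilon_0/2$.

(I) We claim that there is an integer $N$ with the following property. If $\Phi$ increases by at most $1/N$ on $[s-N,s+N]$, then some wall $A\oplus B$ is $\epsilon$-close at $t(s)$ and satisfies there
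$$\|w_I-P_Ax\|_x\le\epsilon. \tag{4.5}$$

Suppose that there are counterexamples with $N\to\infty$. Normalize the points $x$, and pass to limits of $a,b,U_1,U_2$, which we denote by the same letters. The restrictions to $U_1$ of the bodies $C^\vee_{a+rb}$, for $r>0$, are nested and have equal volumes. So they coincide.

Comparing support functions, we see the following for $y\in U_1$ and $\rho>0$. If $y\le\rho(a+rb)$ for one $r>0$, then this holds for every $r>0$, and hence $y\le\rho a$. The symmetric statement holds on $U_2$.

Now let $y_1+y_2\ge0$ with $y_j\in U_j$. We have $y_2\le\rho(a+b)$ for some $\rho>0$, so $y_2\le\rho b$. Thus $-y_1\le\rho'a+\rho b$ for every $\rho'>0$. It follows that $-y_1\le\rho'a$ for every $\rho'>0$, so $y_1\ge0$. Similarly $y_2\ge0$.

Taking $y_1=-y_2$ shows that $U_1\cap U_2=0$. Hence $U_1\oplus U_2$ is the limit of the hyperplanes $U$, and it cuts out a wall $A\oplus B$ with $P_Ax=a$. This wall satisfies the claim for the late terms of the sequence, a contradiction.

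(II) By (4.3), $\Phi$ increases by at most $KL$ on $J$. Subdivide $J$ by at most $KL$ points, including the endpoints, so that $\Phi$ increases by at most $1/N$ on each part. Let $X$ consist of the translates of these points by the integers of absolute value at most $N+1$.

Let $[s-\ell,s+\ell]\subset J\setminus X$ with $\ell\ge1$. Then (I) applies at every point of this interval. The wall is locally constant by the choice of $\epsilon_0$. Distinct summands $A,A'$ satisfy $\|P_Ax-P_{A'}x\|_{Px}=1$, so (4.5) makes $A$ locally constant too. Thus one decomposition $A\oplus B$ serves on the whole interval.

Applying $P_B$ and $P_A$ to (4.5) gives $P_Bw_I\le\epsilon P_Bx$ and $P_Aw_{I^c}\le\epsilon P_Ax$. Hence
$$P_Bw_I\le P_Bw_{I^c},\qquad P_Aw_{I^c}\le P_Aw_I$$
throughout the interval. The first inequality at $s+\ell$ and the second at $s-\ell$ give (4.4). ∎

## 4.3. The estimate in a sector

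Fix $\delta>0$. From here on the constants may depend on $\delta$. Let $\mathcal E$ be the set of $t$ for which $[x(t)]$ is outside the $\delta$-neighborhood of the walls.

By Lemma 3.4(ii), there is $\ell_0$ for which the following holds.

$(*)$ *Let $S$ be a wall, and partition $\{1,\dots,n\}$ into at most three sets. Suppose that for each set $I$ of the partition, some proper summand $B$ of $S$ satisfies $P_Bw_I\le e^{-\ell_0}P_Bx$ at $t$. Then $t\notin\mathcal E$.*

**Lemma 4.2.** *There is $K_0$ with the following property. Let $I_1,I_2,I_3$ be a partition of $\{1,\dots,n\}$ into nonempty sets. Let $L\ge1$ and $R\ge K_0L^3$. If $\kappa\le e^L$ at $t$, at $t-Re_{I_1}$ and at $t-Re_{I_3}$, then $t\notin\mathcal E$.*

*Proof.* Put $p(s_1,s_3)=t-s_1e_{I_1}-s_3e_{I_3}$, and write $u_j=w_{I_j}$.

We have $\kappa\le e^L$ on $p([0,R]^2)$. Indeed, (4.1) bounds $\kappa_i$ by its value at $t-Re_{I_1}$, $t$ or $t-Re_{I_3}$, for $i$ in $I_1$, $I_2$ or $I_3$ respectively.

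The diagonal $p(s,s)$ is a line in the direction $e_{I_2}$. Lemma 4.1 gives $\ell\ge R/(KL)$, a value $s\in[\ell,R-\ell]$, and a wall $S=A\oplus B$ with
$$P_Bu_2\le e^{-\ell}P_B(u_1+u_3),\qquad P_A(u_1+u_3)\le e^{-\ell}P_Au_2 \tag{4.6}$$
at $p(s,s)$.

On the segment $p(s-\sigma,s)$, $0\le\sigma\le\ell/2$, these inequalities hold with $e^{-\ell/2}$ in place of $e^{-\ell}$. Write $y\in U$ as $\sum\xi_i(y)w_i$ and apply Lemma 3.4(ii). On this segment we obtain
$$\|y-Py\|_x\le Ke^{L-\alpha\ell/2}\|y\|_x .$$
So $S$ is $\epsilon_0$-close along the segment if $K_0$ is large.

Apply Lemma 4.1 to this segment, with $I=I_1$. By uniqueness, the resulting wall is $S$. We obtain a point $q=p(s-\sigma,s)$, a number $\ell'$ with $R/(KL^2)\le\ell'\le\ell/2$, and a decomposition $S=A'\oplus B'$ with
$$P_{B'}u_1\le e^{-\ell'}P_{B'}x,\qquad P_{A'}(u_2+u_3)\le e^{-\ell'}P_{A'}x$$
at $q$.

Suppose that every factor of $S$ belongs to $A$ or to $A'$. Then at $q$ we have
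$$u_3\le KPu_3\le Ke^{-\ell'}Px\le2Ke^{-\ell'}x.$$
On the other hand, $1=\xi_i(w_i)\le e^L\|w_i\|_x$ for $i\in I_3$. Since $\ell'\ge K_0L/K$, these are incompatible for large $K_0$.

Hence some factor $D$ belongs to both $B$ and $B'$. At $q$, both $P_Du_1$ and $P_Du_2$ are at most $e^{-\ell'}P_Dx$. It follows that $P_Dx\le 2P_Du_3$, and so
$$P_Du_1\le2e^{-\ell'}P_Du_3.$$
Passing from $q$ to $t$ multiplies $u_1$ by $e^{s-\sigma}$ and $u_3$ by $e^s$. So this inequality also holds at $t$.

Exchanging $I_1$ and $I_3$ gives the corresponding estimate for $u_3$ at $t$, with a factor of the same wall $S$. The first inequality of (4.6) also persists at $t$. For large $K_0$, $(*)$ now applies. ∎

## 4.4. The proof of Theorem 1.3

**Proposition 4.3.** *For $L\ge1$, the Lebesgue measure of $\mathcal E_L=\{t\in\mathcal E:\kappa(t)\le e^L\}$ is bounded by a polynomial in $L$ that does not depend on the simplex.*

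*Proof.* It suffices to bound the cardinality of a finite $1$-separated subset $Y$ of $\mathcal E_L$.

Suppose that we have a partition of $\{1,\dots,n\}$ into $r$ blocks and a number $\beta\ge0$. Assume that $t_i-t_j$ varies by at most $\beta$ over $Y$ whenever $i$ and $j$ are in the same block. Initially, the blocks are singletons and $\beta=0$.

For a large constant $K_1$, put $R=K_1(L+\beta)^3$. Call $t$ and $t'$ *distant* if
$$|(t'-t)_i-(t'-t)_j|\ge R\quad\text{for all } i,j \text{ in different blocks.}$$
We claim that, if $r\ge2$, a pairwise distant subset $Y'\subset Y$ has at most $K(L+\beta)$ points.

(I) Suppose $r\ge3$. For distinct $t,t'\in Y'$, let $I=I(t,t')$ be the block on which $t'-t$ takes its least value. Then
$$\kappa(t-Re_I)\le e^{L+\beta}.$$
This follows from (4.1), by comparison with $t'$ for $i\in I$ and with $t$ for $i\notin I$.

Since $t\in\mathcal E$, Lemma 4.2 shows that $I(t,t')$ does not depend on $t'$. Also $I(t,t')\ne I(t',t)$. So different points of $Y'$ determine different blocks, and $|Y'|\le n$.

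(II) Suppose $r=2$, with blocks $I$ and $I^c$. Fix $t^0\in Y'$. Modulo constants, each $t\in Y'$ differs from a point $t^0+s(t)e_I$ by a vector with entries in $[0,\beta]$. At the latter point $\kappa\le e^{L+\beta}$. The numbers $s(t)$ are at least $R-2\beta$ apart.

Apply Lemma 4.1 between the extreme values of $s(t)$. The intervals of radius $\ell=(R-2\beta)/3$ about the $s(t)$ are disjoint. If $|Y'|>K(L+\beta)$, one of them lies in $J\setminus X$. At the corresponding $t$, the inequalities (4.4) hold with $e^{\beta-\ell}$ in place of $e^{-\ell}$. For large $K_1$, this contradicts $(*)$. The claim is proved.

Take a maximal pairwise distant subset of $Y$. Every point of $Y$ fails to be distant from some member of it. So there are $i,j$ in different blocks, and a subset of $Y$ of cardinality at least $|Y|/(K(L+\beta))$, on which $t_i-t_j$ varies by at most $2R$. Replace $Y$ by this subset, merge the blocks of $i$ and $j$, and replace $\beta$ by $2\beta+2R$.

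After $n-1$ steps there is a single block, and the remaining set has at most $K(1+\beta)^{n-1}$ points. Every value of $\beta$, and every factor lost on the way, is bounded by a fixed polynomial in $L$. ∎

*Proof of Theorem 1.3.* A degenerate simplex has area zero. For a nondegenerate one, (4.2) bounds the area over $\mathcal E$ by
$$K\sum_{L=1}^\infty e^{-(L-1)}\,\mathrm{Leb}(\mathcal E_L).$$
This sum is uniformly bounded by Proposition 4.3. ∎

*Proof of Corollary 1.6.* A class in $H^{n-1}(M,\Sigma;\mathbb R)$ is represented by a closed form with compact support in $M\setminus\Sigma$. By Theorem 1.3, integrating this form over straightened simplices gives a bounded cocycle. So the form vanishes on every class of Gromov norm zero. Such a class therefore maps to zero in $H_{n-1}(M,\Sigma;\mathbb R)$. ∎

# Part 3. The outer automorphism groups

Until Section 6.3, $\Gamma$ is torsion-free and $M=\Omega/\Gamma$.

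The signs of the functionals defining the walls partition $C$ into a locally finite family of cones, the *cells*. The open cells are the *pieces*, and the cells of codimension one are the *facets*. For a cell $G$, let $T_G$ be the intersection of the walls containing $G$. For a piece, we set $T_G=C$.

As in Section 3.3, there are finitely many orbits of cells, and $\Gamma_G$ acts cocompactly on the closure in $\Omega$ of the image of $G$. In particular, $\Gamma_G$ is finitely generated.

# Chapter 5. The rigidity of the pieces

**Proposition 5.1.** *Let $Q$ be a piece. Up to conjugation in $\Gamma$, there are only finitely many restrictions $\psi|_{\Gamma_Q}$ with $\psi\in \mathrm{Aut}(\Gamma)$.*

*Proof.* We regard $Q$ as a subset of $\Omega$. Fix generators $g_1,\dots,g_k$ of $\Gamma_Q$. Fix a triangulation of $M$ and lift it to $\Omega$. Let $\mathcal G$ be the dual graph, whose vertices are the $n$-simplices. The constants below do not depend on $\psi$.

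(I) Send the vertices of the triangulation $\psi^{-1}$-equivariantly to $C$, extend linearly on each simplex, and projectivize. We obtain a map $f:\Omega\to\Omega$ with $f\circ\psi(\gamma)=\gamma\circ f$. It covers a homotopy equivalence of $M$, so it is proper of degree $\pm1$. We orient the source and the target so that the degree is $1$.

For a generic $p\in\Omega$, let $z(p)$ be the sum of the $n$-simplices $\sigma$ with $p\in f(\sigma)$, each counted with its local degree. This is a finite $0$-chain of $\mathcal G$ whose coefficients add up to $1$. It follows that $z(\gamma p)=\psi(\gamma)z(p)$.

Consider a generic path from $p$ to $q$. Its signed intersections with the images of the $(n-1)$-simplices define a $1$-chain of $\mathcal G$ with boundary $z(q)-z(p)$. The $\ell^1$-norm of this chain is at most the number of intersections.

Choose a closed ball $O\subset Q$. The convex hull $O'$ of $O$ and the sets $g_jO$ is compact in $Q$. There are finitely many orbits of $(n-1)$-simplices, and the translates of $O'$ overlap with bounded multiplicity. So Theorem 1.3 gives
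$$\sum_{\tau}\mathrm{area}(f(\tau)\cap O')\le K,$$
where $\tau$ runs over all $(n-1)$-simplices of the lifted triangulation.

Choose $p,p'\in O$ independently and uniformly in an affine chart. By the Crofton formula, the expected number of intersections of the broken segments $[p,p']\cup[p',g_jp]$ with the $f(\tau)$ is bounded. Hence there is a generic $p$ such that $z=z(p)$ satisfies
$$\psi(g_j)z-z=\partial c_j,\qquad\|c_j\|_1\le K\qquad(j=1,\dots,k). \tag{5.1}$$

(II) Write $z=\sum z_\sigma\sigma$, and put
$$\Psi(\sigma)=\sum_{\sigma'}z_{\sigma'}\,d_{\mathcal G}(\sigma,\sigma').$$
Distance functions are $1$-Lipschitz, so (5.1) gives
$$|\Psi(\psi(g_j)^{-1}\sigma)-\Psi(\sigma)|\le K\quad\text{for all }\sigma.$$
Since $\sum z_\sigma=1$, the function $\Psi$ differs from the distance to a base vertex by a bounded function. This last bound may depend on $\psi$.

Fix an equivariant map $\sigma\mapsto x_\sigma\in C$. The size of $x_\sigma$ and the number of vertices grow at most exponentially with the distance to the base vertex. So there is $N$, independent of $\psi$, for which the series
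$$x=\sum_\sigma e^{-N\Psi(\sigma)}x_\sigma$$
converges to a point of $C$. Comparing coefficients, we get
$$e^{-NK}x\le\psi(g_j)x\le e^{NK}x.$$

Thus all the $\psi(g_j)$ move $[x]$ by a uniformly bounded distance. Conjugate $\psi$ by an element of $\Gamma$ that moves $[x]$ into a fixed compact set. Then the $\psi(g_j)$ lie in a fixed finite subset of $\Gamma$. ∎

# Chapter 6. The Dehn twists

## 6.1. The centralizers

**Lemma 6.1.** *Let $G$ be a cell, and let $d\in\Gamma$ commute with a finite-index subgroup of $\Gamma_G$.*

(i) *$d$ preserves every wall meeting the closure of $G$.*

(ii) *Some positive power of $d$ is a scalar on each factor of $T_G$.*

*Proof.* By cocompactness, $d$ has bounded displacement on the closure of $G$ in $C$.

(i) Let $a+b$ be a point of this closure lying in a wall $A\oplus B$. By Proposition 3.8(ii), all the points $sa+b$, for $s>0$, lie in one cell. Letting $s\to\infty$ and $s\to0$, we see that $d$ preserves the open faces of $a$ and $b$. By Lemma 3.4(i), these faces are $A$ and $B$.

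(ii) We use induction on $\dim G$. By convexity, a cell is determined by its position relative to the walls meeting its closure. So $d^2$ preserves $G$ and every cell in its closure. Passing to a power, we may assume that $d$ preserves these cells and each factor of $T_G$.

Let $D$ be a factor that is not a ray. Write $T_G=D\oplus E$, where $E$ may be zero. By Proposition 3.8(i), we have $G=G_D\oplus G_E$, where $G_D$ is cut out of $D$ by a locally finite family of hyperplanes. The projection to $D$ does not increase Hilbert distances. So $d$ has bounded displacement on $G_D$. If $G_D=D$, we apply Lemma 2.1(i).

Otherwise, a hyperplane section $H_1$ of $D$ contains a side of $G_D$ of codimension one. There is a second such section $H_2$. For if not, $G_D$ is one of the two halves of $D\setminus H_1$, and cocompactness keeps it within a bounded distance of $H_1$. This is impossible, because the closure of that half contains an extreme ray of $D$ outside $\mathrm{Cl}(H_1)$.

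Each $H_i\oplus E$ equals $T_{G_i}$ for a cell $G_i$ in the closure of $G$. The group $\Gamma_G\cap\Gamma_{G_i}$ has finite index in $\Gamma_{G_i}$. By induction, we may assume that $d$ is a scalar on each factor of $H_1$ and of $H_2$. If $d$ is a scalar on the whole of some $H_i$, we apply Lemma 2.1(ii).

Suppose that it is not. Then $H_1$ and $H_2$ are walls of the indecomposable divisible cone $D$. By Lemma 3.5, they share the proper summand that spans the top eigenspace of $d$ in $\mathrm{span}\,D$. If $\dim D\ge4$, this contradicts Proposition 3.6. If $\dim D=3$, we apply the same argument to $d^{-1}$. Then $H_1$ and $H_2$ share both of their extreme rays, again a contradiction. ∎

For a piece $Q$, Lemma 6.1 shows that the centralizer of $\Gamma_Q$ in $\Gamma$ is trivial.

Let $F\subset S$ be a facet between pieces $Q$ and $Q'$. Let $Z(F)$ be the centralizer in $\Gamma$ of $\Gamma_Q\cap\Gamma_{Q'}$.

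**Lemma 6.2.** (i) *$Z(F)$ is free abelian of finite rank, and $Z(F)\cap Z_S$ has finite index in it. The squares of its elements lie in $\Gamma_Q\cap\Gamma_{Q'}$.*

(ii) *For distinct walls $S$ and $S'$, we have $Z_S\cap Z_{S'}=\{1\}$.*

(iii) *Let $G\subset S$ be a cell of codimension two. Then exactly four pieces are adjacent to $G$, and $Z_S$ preserves each of them.*

*Proof.* (i) The last assertion follows from Lemma 6.1(i). So squares are central in $Z(F)$, and hence commutators are central. Then $[d,d']^2=[d^2,d']=1$. Since $\Gamma$ is torsion-free, $Z(F)$ is abelian. A discrete abelian linear group is finitely generated. By Lemma 6.1(ii), each element has a positive power in $Z_S$.

(ii) By Lemma 2.1(ii), a nontrivial element of $Z_S$ is not a scalar on $S$. The claim follows from Lemma 3.5 and Proposition 3.6.

(iii) By Proposition 3.8(iii), exactly one other wall $S'$ contains $G$. By Proposition 3.8(ii), $Z_S$ preserves every cell in $S$. So it preserves $S'$ and both sides of $S'$. ∎

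## 6.2. The proof of Theorem 1.4

(I) Let $\mathcal A$ be the set of endomorphisms $\psi$ of $\Gamma$ that agree on each $\Gamma_Q$ with the conjugation by some $c_Q\in\Gamma$. The element $c_Q$ is unique, since $\Gamma_Q$ has a trivial centralizer. Hence $c_{\gamma Q}=\psi(\gamma)c_Q\gamma^{-1}$.

For pieces $Q,Q'$ adjacent along a facet $F$, put
$$d_\psi(Q,Q')=c_Q^{-1}c_{Q'}\in Z(F).$$
This function is $\Gamma$-equivariant. It is identically $1$ if and only if $\psi$ is inner.

Let $d\in Z(F)$. The element $c_Q^{-1}\psi(d)c_Q$ lies in $Z(F)$ and has the same square as $d$. By Lemma 6.2(i), it equals $d$.

Now let $\psi'\in\mathcal A$ have conjugating elements $c'_Q$. Those of $\psi\psi'$ are $\psi(c'_Q)c_Q$. Therefore
$$d_{\psi\psi'}(Q,Q')=c_Q^{-1}\psi\big(d_{\psi'}(Q,Q')\big)c_{Q'}=d_{\psi'}(Q,Q')\,d_\psi(Q,Q'). \tag{6.1}$$

(II) There are finitely many orbits of pieces. By Proposition 5.1, the automorphisms in $\mathcal A$ form a subgroup of finite index in $\mathrm{Aut}(\Gamma)$.

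Let $\mathcal A_0$ consist of those automorphisms for which every $d_\psi(Q,Q')$ lies in $Z_S$, where $S$ is the wall between $Q$ and $Q'$. There are finitely many orbits of facets. So $\mathcal A_0$ is also a subgroup of finite index, by (6.1) and Lemma 6.2(i).

Let $\psi\in\mathcal A_0$, and consider the four pieces around a cell of codimension two in $S\cap S'$. Let $u,v\in Z_S$ be the values of $d_\psi$ on the two facets in $S$, crossed in the same direction. Define $u',v'\in Z_{S'}$ likewise.

With suitable labels, the two routes from a piece to the opposite one give $uu'=v'v$. By Lemma 6.2(iii), $v$ commutes with $v'$. Thus $v^{-1}u=v'u'^{-1}$, and Lemma 6.2(ii) gives $u=v$.

Any two facets in $S$ are joined by a chain of such adjacencies. So $d_\psi$ depends only on the co-oriented wall that is crossed. It is therefore an element of the group $\mathcal T$ of functions $\tau$ on the co-oriented walls satisfying
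$$\tau(S)\in Z_S,\qquad\tau(-S)=\tau(S)^{-1},\qquad\tau(\gamma S)=\gamma\tau(S)\gamma^{-1}.$$
Here $-S$ is $S$ with the opposite co-orientation. Evaluation at the $S_i$ identifies $\mathcal T$ with $\mathcal T_{S_1}\oplus\dots\oplus\mathcal T_{S_m}$.

(III) Conversely, let $\tau\in\mathcal T$. Fix a piece $Q_0$ and put $c_{Q_0}=1$. Put $c_{Q'}=c_Q\tau(S)$ whenever one passes from $Q$ to an adjacent piece $Q'$ by crossing $S$ positively.

If $S$ and $S'$ cross, then $\tau(S)$ preserves the co-oriented wall $S'$. By equivariance, it commutes with $\tau(S')$. So the rule is consistent around every cell of codimension two. Since $\Omega$ is simply connected, the elements $c_Q$ are well defined.

Equivariance gives $c_{\gamma Q}=c_{\gamma Q_0}\gamma c_Q\gamma^{-1}$. It follows that
$$\psi_\tau(\gamma)=c_{\gamma Q_0}\gamma$$
defines an element of $\mathcal A$ with $d_{\psi_\tau}=\tau$. We call $\psi_\tau$ the *Dehn twist* by $\tau$. If $\tau$ is supported on an embedded two-sided hypersurface, this is the usual twist of the corresponding splitting.

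By (6.1), both compositions of $\psi_\tau$ and $\psi_{\tau^{-1}}$ are inner. So $\psi_\tau$ is an automorphism. We have shown that $\mathcal A_0/\mathrm{Inn}(\Gamma)\cong\mathcal T$.

Finally, suppose that $\Sigma_i$ is two-sided. By definition, $\mathcal T_{S_i}$ is central in $\Gamma_{S_i}$. Conversely, a central element has bounded displacement on $S_i$, so it lies in $Z_{S_i}$ by Lemma 2.1(i). ∎

## 6.3. The proof of Corollary 1.5

We now allow torsion. By Selberg's lemma, $\Gamma$ has a torsion-free characteristic subgroup $\Gamma_0$ of finite index. Its centralizer in $\Gamma$ is trivial by Lemma 2.1(i). So an automorphism of $\Gamma$ is determined by its restriction to $\Gamma_0$.

Hence the quotient of $\mathrm{Aut}(\Gamma)$ by the conjugations by elements of $\Gamma_0$ embeds in $\mathrm{Out}(\Gamma_0)$. This quotient maps onto $\mathrm{Out}(\Gamma)$. By Theorem 1.4, $\mathrm{Out}(\Gamma)$ is virtually free abelian of finite rank, and it is finite if there is no wall. The same applies to every finite-index subgroup of $\Gamma$.

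Suppose that there is a wall $S$. Let $\Lambda$ be the subgroup of $\Gamma_0$ preserving the span of each factor of $S$. The intersection of a finitely generated linear group with an algebraic subgroup is separable [6]. By Scott's criterion [19], the closed hypersurface defined by $S$ and $\Lambda$ embeds in a finite cover of $\Omega/\Gamma_0$.

If this hypersurface is one-sided, pass to the double cover dual to it modulo $2$, where its preimage is two-sided. By Theorem 2.2(ii), the fundamental group of the resulting hypersurface has an infinite center. Theorem 1.4 then shows that the outer automorphism group of the cover is infinite. ∎

# Chapter 7. Examples

For $n=3$, the walls are the properly embedded triangles. Each two-sided torus contributes $\mathbb Z^2$ in Theorem 1.4, in agreement with [4] and [14].

For any $n\ge3$, a two-sided torus covered by a simplex of codimension one, as in [9], contributes $\mathbb Z^{n-1}$.

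For $n\ge4$, a wall that is a cone over an ellipsoid, as in [8], has two factors of different dimensions. When its hypersurface is two-sided, it contributes $\mathbb Z$. Such walls are not simplices, so the simplices alone do not account for the outer automorphism group.

Both hypotheses of Theorem 1.4 are needed. For $n=2$, every line section is a wall, and the outer automorphism group is a mapping class group. The $n$-torus is a quotient of a simplex, which is decomposable, and its outer automorphism group is $\mathrm{GL}(n,\mathbb Z)$.
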